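\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}

\title{The centralizer of $C^\infty$-generic dissipative diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smale asked whether a typical diffeomorphism commutes only with its iterates. We give a positive answer in class $C^\infty$ for dissipative diffeomorphisms, in every dimension and with no hyperbolicity assumption. For a $C^\infty$-generic diffeomorphism $f$ of a closed manifold, every smooth diffeomorphism commuting with $f$ agrees with an iterate of $f$ on each connected wandering open set whose volume decays exponentially, either in the future or in the past. Consequently the centralizer is trivial whenever $f$ has a volume contracting attractor with dense basin. This applies to Newhouse domains, where infinitely many sinks coexist, and to discrete Lorenz attractors.
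\end{abstract}

\maketitle

\section{Introduction}

A central aim of the theory of dynamical systems is to find out which properties hold for typical systems. Much is known in the $C^1$-topology, thanks to perturbation lemmas that allow one to close or connect orbits. Those lemmas are not available in the $C^\infty$-topology. There, Newhouse \cite{Ne74,Ne79} showed that uniform hyperbolicity fails to be dense even among area contracting maps of a disc, and that infinitely many sinks can coexist generically.

Symmetry is one of the features expected to be exceptional. The twelfth problem on Smale's list \cite{Sm} asks whether every diffeomorphism can be $C^r$-approximated by one that commutes only with its own iterates, and a stronger form asks whether this property is generic. Kopell \cite{Ko} settled the case of the circle. Bonatti, Crovisier and Wilkinson \cite{BCW} proved genericity for $r=1$ on every closed manifold; in that topology the property need not hold on an open and dense set \cite{BCVW}. For $r\ge2$ and in dimension at least two, the published genericity results that we know of assume some hyperbolicity. Palis and Yoccoz treated $C^\infty$ Axiom A diffeomorphisms with strong transversality \cite{PY1} and Anosov diffeomorphisms of tori \cite{PY2}. Fisher \cite{Fi} treated non-Anosov Axiom A diffeomorphisms without cycles, Rocha and Varandas \cite{RV} hyperbolic basic sets, and Burslem \cite{Bu} some partially hyperbolic systems. Recent work on centralizer rigidity, such as \cite{DWWX,WW}, concerns perturbations of algebraic partially hyperbolic maps.

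The situation for flows is similar. Leguil, Obata and Santiago \cite{LOS} proved that $C^1$-generic vector fields have quasi-trivial centralizer, and Obata \cite{Ob} studied the diffeomorphisms that commute with such flows. In class $C^\infty$, Bonomo, Rocha and Varandas \cite{BRV} replaced uniform hyperbolicity by Komuro-expansiveness and obtained an open and dense set of geometric Lorenz attractors with trivial centralizer. Their work raises the question of how much has to be known about an attractor in order to rule out symmetries.

Our first goal is to show that, for diffeomorphisms, contraction of volume is enough. If $f$ is $C^\infty$-generic, every element of its centralizer is an iterate of $f$ on each connected wandering open set whose volume decays exponentially in one direction of time (Theorem~\ref{thm:local}). Nothing is assumed about the limit sets, or about the other direction of time. Our second goal is to make this global. The centralizer is trivial when such sets are dense and have a common rate of decay (Theorem~\ref{thm:global}). This answers Smale's question, in its generic form and in class $C^\infty$, on the whole open set of dissipative diffeomorphisms (Corollary~\ref{cor:open}). We do not solve the problem for all of $\Diff^\infty(M)$: the method says nothing about the interior of the non-wandering set, or about wandering sets whose volume decays subexponentially in both directions.

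Section~\ref{sec:statements} contains the definitions and the statements. The local theorem is proved in Section~\ref{sec:local} and the global results in Section~\ref{sec:global}. Examples and open questions are collected in Section~\ref{sec:examples}.

\section{Preliminaries and statement of the main results}\label{sec:statements}

\subsection{Preliminaries}

Let $M$ be a closed connected $C^\infty$ manifold of dimension $n\ge1$. We fix an embedding $M\subset\R^\ell$, give $M$ the induced Riemannian metric, and write $\vol$ for its volume. The group $\Diff^\infty(M)$ carries the $C^\infty$-topology, which makes it a Baire space.

\subsubsection{Wandering sets and attractors}

Let $f\in\Diff^\infty(M)$. An open set $U$ is \emph{wandering} if $f^k(U)\cap U=\emptyset$ for all $k\ne0$. The chain recurrent set $R(f)$ is compact and invariant and contains all limit sets. Every point outside it has a wandering neighborhood. Moreover, any neighborhood of $R(f)$ contains $R(f')$ for all $f'$ sufficiently $C^0$-close to $f$ (see \cite{Co}).

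An open set $V$ is a \emph{trapping region} if $f(\overline V)\subset V$. Its \emph{attractor} and its \emph{basin} are
$$
A_V=\bigcap_{k\ge0}f^k(\overline V)\qquad\text{and}\qquad W_V=\bigcup_{k\ge0}f^{-k}(V).
$$
We do not require $A_V$ to be transitive or connected. Every point of $W_V\setminus A_V$ has a wandering neighborhood.

\subsubsection{Dissipation}

The \emph{dissipation rate} of a nonempty open set $U$ is
$$
\lambda_f(U)=\limsup_{k\to+\infty}\Big(-\frac1k\log\vol f^k(U)\Big)\ge0 .
$$
It does not depend on the metric, it is the same for $U$ and $f(U)$, and it cannot decrease when $U$ is replaced by a smaller open set.

\begin{definition}
For $\lambda\ge0$, let $D_\lambda(f)$ be the union of the wandering open sets $U$ such that $\lambda_f(U)>\lambda$ or $\lambda_{f^{-1}}(U)>\lambda$. The \emph{dissipative wandering set} of $f$ is $D(f)=D_0(f)$.
\end{definition}

If $|\det Df^N|<1$ on an attractor $A_V$ for some $N\ge1$, then $\lambda_f(V)>0$. In particular, $D(f)$ is nonempty when $f$ has a hyperbolic periodic sink or source.

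A diffeomorphism of a closed manifold cannot contract volume everywhere, so the global notion of dissipativity has to allow both signs.

\begin{definition}\label{def:diss}
A diffeomorphism $f$ is \emph{dissipative} if $R(f)$ is the union of two compact invariant sets $R^-$ and $R^+$ such that, for some $N\ge1$,
$$
|\det Df^N|<1\ \text{ on }R^-\qquad\text{and}\qquad|\det Df^N|>1\ \text{ on }R^+ .
$$
\end{definition}

\subsubsection{Centralizers}

The \emph{centralizer} of $f$ is the group $\cZ^\infty(f)$ of all $g\in\Diff^\infty(M)$ with $g\circ f=f\circ g$. It is \emph{trivial} if it equals $\langle f\rangle=\{f^k:k\in\Z\}$.

We measure $C^s$ norms of maps $M\to M\subset\R^\ell$ in a fixed finite atlas. We write $\cG(s,N)$ for the set of $C^s$ diffeomorphisms $g$ such that $g$ and $g^{-1}$ have $C^s$ norm at most $N$.

\subsection{Statement of the main results}

\subsubsection{Centralizers on dissipative wandering sets}

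The first theorem makes no assumption on the dynamics.

\begin{theorem}\label{thm:local}
There is a residual set $\cR\subset\Diff^\infty(M)$ with the following property. If $f\in\cR$, $g\in\cZ^\infty(f)$ and $W$ is a connected component of $D(f)$, then $g=f^k$ on $W$ for some $k\in\Z$.
\end{theorem}

From now on $\cR$ denotes the residual set constructed in Subsection~\ref{sub:proof}.

Let us comment on the proof and on what it borrows. Along a wandering orbit, a symmetry is constrained once by the future and once by the past, and a perturbation can make the two constraints incompatible. This scheme is due to Kopell \cite{Ko} and to Palis and Yoccoz \cite{PY1}, who obtain the constraints from linearization at periodic points. The division into a local statement and a bound on the exponent $k$ follows \cite{BCW}.

Here there are no linearizing coordinates and no invariant foliations. Instead, Besicovitch's volume inequality gives a strongly contracted curve across every small cube. Along such a curve a symmetry is determined, up to a small error, by a bounded number of parameters. This is a rough substitute for the normal forms on stable leaves of \cite{GK}. We then show that the constraints are incompatible by counting, in the spirit of the $\varepsilon$-entropy of Kolmogorov and Tikhomirov \cite{KT}. All perturbations are taken from one finite-dimensional family, which is why they can be made small in the $C^\infty$-topology.

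A single sink already restricts the whole centralizer.

\begin{corollary}\label{cor:roots}
Let $f\in\cR$ satisfy $D(f)\ne\emptyset$. Then $\cZ^\infty(f)=\langle f\rangle\times H$, where $H$ is a torsion-free group acting trivially on a nonempty open set. In particular, $f$ has no smooth root of order at least two and no nontrivial smooth symmetry of finite order.
\end{corollary}

\subsubsection{Centralizers of dissipative diffeomorphisms}

With a uniform dissipation rate, the exponents of different components can be compared.

\begin{theorem}\label{thm:global}
Let $f\in\cR$ and $\lambda>0$. Every $g\in\cZ^\infty(f)$ coincides with an iterate of $f$ on each connected component of the closure of $D_\lambda(f)$. In particular, if $D_\lambda(f)$ is dense in $M$, then the centralizer of $f$ is trivial.
\end{theorem}

\begin{corollary}\label{cor:attractor}
Let $f\in\cR$ have a trapping region $V$ with $\lambda_f(V)>0$. Every $g\in\cZ^\infty(f)$ coincides with an iterate of $f$ on each connected component of $\overline{W_V}$. If the basin $W_V$ is dense, then the centralizer of $f$ is trivial.
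\end{corollary}

\begin{corollary}\label{cor:open}
The dissipative diffeomorphisms form a $C^1$-open subset of $\Diff^\infty(M)$, and a $C^\infty$-generic dissipative diffeomorphism has trivial centralizer.
\end{corollary}

\section{Centralizer on dissipative wandering sets}\label{sec:local}

Here we prove Theorem~\ref{thm:local}. We begin with a lemma on polynomial interpolation (Lemma~\ref{lem:interp}). It is used to show that very few jets are compatible with a dissipative future (Proposition~\ref{prop:future}). Next we show that the past of almost any wandering point determines a definite proportion of the Taylor coefficients of a symmetry from the coefficients of lower order (Proposition~\ref{prop:past}). The pigeonhole principle then yields the perturbation result (Proposition~\ref{prop:perturb}), and Baire's theorem finishes the proof.

Near a point of $M$ we use the normal coordinates $z\in\R^n$ given by an orthonormal frame. In these coordinates the derivatives of order at most $s$ of the maps in $\cG(s,N)$ are bounded independently of the point and of the frame. The letter $C$ and the symbol $O(\cdot)$ refer to constants that do not depend on the scale parameters $\rho$ and $\Lambda$, nor on the choice of maps within a set $\cG(s,N)$.

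\subsection{Interpolation along chains}

Let $\cP_m$ be the space of real polynomials of degree at most $m$ on $\R^n$. Its dimension is at most $(m+1)^n$. By a \emph{cube} we mean a closed cube contained in $(-1,1)^n$, with rational vertices and with edges parallel to the axes. A \emph{$K$-chain across} a cube $Q$ is a set of $K+1$ points of $Q$ whose $i$-th coordinates, for some $i$, are equally spaced from one end of the $i$-th edge of $Q$ to the other.

\begin{lemma}\label{lem:interp}
Let $K,m\ge1$, and let a $K$-chain $Z_Q$ be given across every cube $Q$. There are cubes $Q_1,\dots,Q_a$ and points $y_1,\dots,y_b\in(-1,1)^n$, with
$$
a\le\frac{(m+1)^n}{K+1}\qquad\text{and}\qquad b\le K(m+1)^{n-1},
$$
such that no nonzero element of $\cP_m$ vanishes on $Z_{Q_1}\cup\dots\cup Z_{Q_a}\cup\{y_1,\dots,y_b\}$.
\end{lemma}

\begin{proof}
The main point is the following.

\smallskip
\noindent\textbf{Claim:} \emph{If $E\subset\cP_m$ is a subspace with $\dim E>K(m+1)^{n-1}$, then for some cube $Q$ the evaluation map $E\to\R^{Z_Q}$ is onto.}
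\smallskip

We first show that at some point $c\in(-1,1)^n$ every $K$-jet is the jet of an element of $E$. Suppose not. On an open set where the rank of the $K$-jet map is maximal, the annihilators of its images form a smooth vector bundle of positive rank. A nonzero local section of this bundle is a linear differential equation
$$
\sum_{|\alpha|\le j}c_\alpha(z)\,\partial^\alpha P(z)=0,\qquad j\le K,
$$
satisfied by all $P\in E$. We take $j$ so that some coefficient with $|\alpha|=j$ is nonzero at some point $z^*$. After a linear change of variables, the equation reads near $z^*$
$$
\partial_1^jP=\sum_{|\alpha|\le j,\ \alpha_1<j}b_\alpha\,\partial^\alpha P
$$
with smooth coefficients. Differentiating it and using induction on $\beta_1$, we see that every $\partial^\beta P(z^*)$ is determined by the numbers $\partial^\alpha P(z^*)$ with $\alpha_1<j$. Only those with $|\alpha|\le m$ can be nonzero. Hence $\dim E\le K(m+1)^{n-1}$, a contradiction.

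So there are $P_{i,l}\in E$, for $1\le i\le n$ and $0\le l\le K$, with
$$
P_{i,l}(z)=(z_i-c_i)^l+O(|z-c|^{K+1}).
$$
Let $Q$ be a cube of small side $\delta$ containing $c$, and let $i$ be the direction of its chain. For $z\in Z_Q$ we have $\delta^{-l}P_{i,l}(z)=t^l+O(\delta)$, where $t=(z_i-c_i)/\delta$. These $K+1$ values of $t$ lie in $[-1,1]$ and are spaced by $1/K$, so their Vandermonde determinant is a nonzero number independent of $\delta$. The matrix $(P_{i,l}(z))_{l,z}$ is therefore invertible for small $\delta$. This proves the claim.

Start with $E=\cP_m$. As long as $\dim E>K(m+1)^{n-1}$, choose $Q$ by the claim and replace $E$ by the subspace of its elements that vanish on $Z_Q$. Each step lowers the dimension by $K+1$. When this process stops, impose vanishing at single points, each of which lowers the dimension by one, until $E=0$.
\end{proof}

\subsection{Constraints from a dissipative future}

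We use the following classical inequality (see \cite{Be} and \cite[Section~5.6]{BBI}).

\begin{lemma}[Besicovitch]\label{lem:bes}
Give an $n$-dimensional cube any smooth Riemannian metric, and let $d_i$ be the infimum of the lengths of the curves in the cube that join its $i$-th pair of opposite faces. Then the volume of the cube is at least $d_1d_2\cdots d_n$.
\end{lemma}

For $f\in\Diff^\infty(M)$ and an open set $B$, let $\cT(f,B,m,N)$ be the set of $u\in\cG(m+1,N)$ for which there is $G\in\cG(m+1,N)$ with
\begin{equation}\label{eq:tame}
f^k\circ u=G\circ f^k\quad\text{on }B,\quad\text{for all }k\ge1 .
\end{equation}

\begin{proposition}\label{prop:future}
Given $\lambda,\eta>0$ and $\Gamma\ge1$, there is $m_0$ such that the following holds for all $m\ge m_0$ and all $N$. Assume that $\|Df^{-1}\|\le\Gamma$ on $M$, that $\lambda_f(B)>\lambda$, and that $x_0\in B$. Then there is a sequence of numbers $\rho$ tending to $0$, for each of which $\cT(f,B,m,N)$ can be divided into at most $C\rho^{-\eta m^{n+1}}$ classes so that any two maps $u,\tilde u$ in the same class satisfy
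\begin{equation}\label{eq:class}
|\partial^\alpha(u-\tilde u)(x_0)|\le C\rho^{\,m+1-|\alpha|}\qquad\text{for }|\alpha|\le m .
\end{equation}
Here $u$ and $\tilde u$ are regarded as maps into $\R^\ell$, in normal coordinates at $x_0$.
\end{proposition}

\begin{proof}
Choose an integer $q\ge1$ with $\Gamma e^{-\lambda q/n}\le e^{-1}$, and put $\kappa=\ell q^n(1+\log\Gamma)$. Choose first $K$ and then $m_0\ge q$ so large that
\begin{equation}\label{eq:K}
(m+1)^{n+1}\Big(\frac{\kappa}{K+1}+\frac{\ell K}{m+1}\Big)\le\eta\, m^{n+1}\qquad\text{for all }m\ge m_0 .
\end{equation}
Fix $m\ge m_0$. There is a sequence of integers $T\to\infty$ with $\vol f^T(B)\le e^{-\lambda T}$. Define $\rho$ by $\rho^{m+1}=e^{-T}$. For large $T$, the set $\rho[-1,1]^n$ of the normal chart at $x_0$ lies in $B$.

\smallskip
\noindent\emph{Step 1: choice of the interpolation points.}
Let $Q$ be a cube. Apply Lemma~\ref{lem:bes} to the metric on $Q$ pulled back by $z\mapsto f^T(\rho z)$. We obtain a curve joining two opposite faces of $Q$ whose image has length at most $2e^{-\lambda T/n}$. This curve contains a $K$-chain $Z_Q^T$ across $Q$, and
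\begin{equation}\label{eq:diam}
\operatorname{diam}f^T(\rho Z_Q^T)\le2e^{-\lambda T/n}.
\end{equation}
There are countably many cubes. Passing to a diagonal subsequence, we may assume that for every $Q$ the chains $Z_Q^T$ converge to a $K$-chain $Z_Q$ across $Q$.

Take $Q_1,\dots,Q_a$ and $y_1,\dots,y_b$ from Lemma~\ref{lem:interp}, and set
$$
Z^T=Z_{Q_1}^T\cup\dots\cup Z_{Q_a}^T\cup\{y_1,\dots,y_b\}.
$$
Evaluation at the limit points is injective on $\cP_m$, and evaluation depends continuously on the points. Hence, for any fixed norm on $\cP_m$ and all large $T$,
\begin{equation}\label{eq:norming}
\|P\|\le C\max_{z\in Z^T}|P(z)|\qquad\text{for all }P\in\cP_m .
\end{equation}

\smallskip
\noindent\emph{Step 2: the classes.}
Pick a point $p_i\in f^T(\rho Z_{Q_i}^T)$ for each $i\le a$, and normal coordinates at $p_i$. For each $u\in\cT(f,B,m,N)$ choose $G$ as in \eqref{eq:tame}, and record
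\begin{itemize}
\item[(i)] the partial derivatives of $G$ of orders $0,\dots,q-1$ at each $p_i$, rounded to multiples of $(e\Gamma)^{-T}$;
\item[(ii)] the coordinates of each $u(\rho y_i)$, rounded to multiples of $\rho^{m+1}$.
\end{itemize}
Two maps are in the same class if their records agree.

All the recorded numbers are bounded. There are at most $\ell q^n$ of them at each $p_i$, and $(e\Gamma)^{T\ell q^n}=\rho^{-\kappa(m+1)}$. So the number of classes is at most $C\rho^{-(m+1)(\kappa a+\ell b)}$. By Lemma~\ref{lem:interp} and \eqref{eq:K}, this is at most $C\rho^{-\eta m^{n+1}}$.

\smallskip
\noindent\emph{Step 3: maps in the same class.}
Let $u,\tilde u$ be in the same class, with associated maps $G,\tilde G$. By Taylor's formula at $p_i$, by \eqref{eq:diam} and by the choice of $q$,
$$
|G-\tilde G|\le C\big((e\Gamma)^{-T}+e^{-\lambda qT/n}\big)\le C(e\Gamma)^{-T}\quad\text{on }f^T(\rho Z_{Q_i}^T).
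$$
The map $f^{-T}$ is $\Gamma^T$-Lipschitz for the Riemannian distance, which is comparable to the Euclidean one. So \eqref{eq:tame} gives $|u-\tilde u|\le Ce^{-T}=C\rho^{m+1}$ on $\rho Z_{Q_i}^T$. By (ii), the same bound holds on all of $\rho Z^T$.

On $[-1,1]^n$, the map $z\mapsto(u-\tilde u)(\rho z)$ differs by $O(\rho^{m+1})$ from its Taylor polynomial of degree $m$ at $0$. Applying \eqref{eq:norming} to the components of this polynomial, we find that its coefficients are $O(\rho^{m+1})$. This is \eqref{eq:class}.
\end{proof}

\subsection{Constraints from an arbitrary past}

Let $B$ be a wandering open set for $f$ and put $F=f^{-1}$. The sets $F^k(B)$ are disjoint, so the sum of their volumes is finite. Hence almost every $x_0\in B$ satisfies
\begin{equation}\label{eq:sum}
\sum_{k\ge0}|\det DF^k(x_0)|<\infty .
\end{equation}
Fix such a point and an integer $m\ge4$. We stop the orbit the first time some direction has been contracted by a factor $\Lambda$. Up to that time, all the other relevant quantities are bounded by powers of $\Lambda$ that depend only on $n$.

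\begin{lemma}\label{lem:stop}
Let $\Lambda$ be large and $\tau=\Lambda^{-3n}$. There are an integer $T\ge1$ and orthonormal frames at $x_0$ and $F^T(x_0)$ such that, in the corresponding normal coordinates,
\begin{equation}\label{eq:normal}
F^T(\tau z)=\tau L\,S(z)\qquad\text{for }|z|\le1 ,
\end{equation}
where
\begin{itemize}
\item[(i)] $L=\operatorname{diag}(\sigma_1,\dots,\sigma_n)$, with $0<\sigma_1\le\Lambda^{-1}$ and $0<\sigma_i\le C\Lambda^{n-1}$ for all $i$;
\item[(ii)] $S(0)=0$, $DS(0)=I$ and $\|S-\id\|_{C^{m+1}}\le C\Lambda^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $L_k=DF^k(x_0)$, $J_k=|\det L_k|$ and $a_k=\|L_k^{-1}\|$. Considering singular values, we have
$$
J_k\ge a_k^{-n}\qquad\text{and}\qquad\|L_k\|\le J_k\,a_k^{n-1}.
$$
By \eqref{eq:sum}, $a_k\to\infty$. Let $T$ be the first integer with $a_T\ge\Lambda$. Then $T\Lambda^{-n}\le\sum_{k<T}J_k$, and $a_T\le Ca_{T-1}$. Therefore
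\begin{equation}\label{eq:poly}
T\le C\Lambda^n,\qquad\|L_k^{-1}\|\le C\Lambda,\qquad\|L_k\|\le C\Lambda^{n-1}\qquad(0\le k\le T).
\end{equation}
Set $L=L_T$. The singular value decomposition of $L$ gives frames for which (i) holds.

Let $F_k$ be the expression of $F$ in normal coordinates at $F^k(x_0)$ and $F^{k+1}(x_0)$. For $0\le k<T$ and $|z|\le2$, define
$$
S_k(z)=(\tau L_{k+1})^{-1}F_k(\tau L_kz).
$$
Then $S_k(0)=0$ and $DS_k(0)=I$. By \eqref{eq:poly}, for $2\le i\le m+1$ the derivatives of $S_k$ of order $i$ are bounded by $C\tau^{i-1}\Lambda^{1+(n-1)i}\le C\Lambda^{-n-1}$. Hence $\|S_k-\id\|_{C^{m+1}}\le C\Lambda^{-n-1}$.

If a map $S'$ of the unit ball satisfies $\|S'-\id\|_{C^{m+1}}\le1$, the chain rule gives $\|S_k\circ S'-S'\|_{C^{m+1}}\le C\Lambda^{-n-1}$. Since $T\le C\Lambda^n$, induction shows that $S=S_{T-1}\circ\dots\circ S_0$ is defined on the unit ball and satisfies (ii) for large $\Lambda$. Formula \eqref{eq:normal} holds by construction.
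\end{proof}

For $j\ge4$, consider the multi-indices of degree $j$ that are concentrated on the contracted variable:
$$
I_j=\Big\{\alpha:\ |\alpha|=j,\ \ \alpha_2+\dots+\alpha_n\le\frac{j}{2n}\Big\}.
$$
Letting each of $\alpha_2,\dots,\alpha_n$ range over the integers in $[0,j/(2n^2)]$, we get
\begin{equation}\label{eq:card}
\#I_j\ge\Big(\frac{j}{2n^2}\Big)^{n-1}.
\end{equation}

\begin{proposition}\label{prop:past}
Fix $N$. Let $\Lambda$ be large, take $T$ and the coordinates of Lemma~\ref{lem:stop}, and let $4\le j\le m$. Let $\varphi\in\cG(m+1,N)$ satisfy $F^T\circ\varphi=\varphi\circ F^T$ near $x_0$. Assume that the Taylor polynomial of degree $j$ of $\varphi$ at $x_0$, written in the coordinates at $x_0$, has the form
$$
z+\sum_{\alpha\in I_j}w_\alpha z^\alpha e_1+E(z),
$$
where the coefficients of $E$ have size at most $\Lambda^{-(3n+1)j}$. Then $|w_\alpha|\le C\Lambda^{-j/4}$ for all $\alpha\in I_j$.
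\end{proposition}

\begin{proof}
Put $\varepsilon=\Lambda^{-(3n+1)j}$, $W(z)=\sum w_\alpha z^\alpha e_1$ and $\varphi_\tau(z)=\tau^{-1}\varphi(\tau z)$. The $j$-jet of $\varphi_\tau$ at $0$ is that of $\id+\tau^{j-1}W$, up to an error $O(\varepsilon/\tau)$.

Since $S(0)=0$, $DS(0)=I$ and $W$ is homogeneous of degree $j\ge2$, conjugation by $S$ does not change the $j$-jet of $\id+\tau^{j-1}W$. Both $S$ and $S^{-1}$ are bounded in $C^{j+1}$ on a ball of fixed radius. So the $j$-jet of $S\circ\varphi_\tau\circ S^{-1}$ at $0$ is a uniformly Lipschitz function of the $j$-jet of $\varphi_\tau$. Consequently,
\begin{equation}\label{eq:jet}
S\circ\varphi_\tau\circ S^{-1}=\id+\tau^{j-1}W+O(\varepsilon/\tau)\qquad\text{as $j$-jets at }0 .
\end{equation}

By \eqref{eq:normal} and the commutation relation, $\varphi$ moves $F^T(x_0)$ by at most $C\tau\Lambda^{n-1}$. So $\varphi$ has an expression $\psi$ in the normal coordinates at $F^T(x_0)$, with bounded derivatives. Near $0$ the commutation relation becomes
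$$
S\circ\varphi_\tau\circ S^{-1}(z)=(\tau L)^{-1}\psi(\tau Lz).
$$
Compare the coefficients of $z^\alpha$ in the first components, use \eqref{eq:jet}, and divide by $\tau^{j-1}$. This gives
$$
|w_\alpha|\le C\sigma_1^{\alpha_1-1}\sigma_2^{\alpha_2}\cdots\sigma_n^{\alpha_n}+C\varepsilon\tau^{-j}.
$$
The last term equals $C\Lambda^{-j}$. Write $b=j-\alpha_1\le j/(2n)$. By Lemma~\ref{lem:stop}(i), the first term is at most
$$
C\Lambda^{-(j-b-1)+(n-1)b}=C\Lambda^{-j+1+nb}\le C\Lambda^{-j/2+1}\le C\Lambda^{-j/4}.
$$
This proves the proposition.
\end{proof}

\subsection{The perturbation argument}

Let $B$ be a nonempty open set. A pair of commuting diffeomorphisms $(f,g)$ is \emph{free on $B$} if $B$ is wandering for $f$ and
$$
f^k(g(B))\cap B=\emptyset\qquad\text{for all }k\in\Z .
$$
Let $\cF(B,s,N)$ be the closure in $\Diff^\infty(M)$ of the set of $f$ such that $(f,g)$ is free on $B$ for some $g\in\cG(s+1,N)$. Since $B$ is open, freeness passes to $C^1$ limits. By the Arzel\`a--Ascoli theorem, for every $f\in\cF(B,s,N)$ there is $g\in\cG(s,N)$ such that $(f,g)$ is free on $B$.

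\begin{proposition}\label{prop:perturb}
Given $\lambda>0$ and $\Gamma\ge1$, there is an integer $s=s(\lambda,\Gamma)$ with the following property. If $\|Df^{-1}\|\le\Gamma$ and $\lambda_f(B)>\lambda$, then $f$ is not an interior point of $\cF(B,s,N)$, for any $N$.
\end{proposition}

\begin{proof}
Put $c=(2n^2)^{1-n}$ and choose $\eta>0$ with
\begin{equation}\label{eq:eta}
(3n+1)\,4^{n+1}\eta<c/8 .
\end{equation}
Let $m_0$ be given by Proposition~\ref{prop:future}. Fix an integer $p\ge4$ with $4p\ge m_0$, and set $m=4p$ and $s=m+1$.

Suppose that $f$ is an interior point of $\cF(B,s,N)$. Then $B$ is wandering for $f$, and we fix $x_0\in B$ satisfying \eqref{eq:sum}.

\smallskip
\noindent\emph{Step 1: a family of perturbations.}
For large $\Lambda$, use the coordinates at $x_0$ given by Lemma~\ref{lem:stop}. Let $I=I_p\cup\dots\cup I_{2p}$. By \eqref{eq:card}, $\#I\ge cp^n$. Fix a smooth radial function $\chi$ with small support contained in $B$ and equal to $1$ near $x_0$. For $w\in[0,\delta]^I$ set
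$$
h_w(z)=z+\chi(z)\sum_{\alpha\in I}w_\alpha z^\alpha e_1,\qquad f_w=f\circ h_w ,
$$
where $h_w$ is extended by the identity outside the chart.

As $\delta\to0$ we have $h_w\to\id$ in the $C^\infty$-topology, uniformly in $w$ and in the orthonormal frame. So we can fix $\delta>0$, independent of $\Lambda$, such that each $h_w$ is a diffeomorphism preserving $B$, the maps $h_w^{\pm1}$ are bounded in $C^{s}$, and $f_w\in\cF(B,s,N)$. Choose $g_w\in\cG(s,N)$ such that $(f_w,g_w)$ is free on $B$, and put $u_w=g_w\circ h_w^{-1}$.

The $f_w$-orbit of $g_w(B)$ avoids $B$, so $f_w^k=f^k$ on $g_w(B)$ for every $k\in\Z$. Since $B$ is wandering, on $B$ we have $f_w^k=f^k\circ h_w$ and $f_w^{-k}=f^{-k}$ for $k\ge1$. The commutation of $g_w$ with $f_w$ therefore gives, for all $k\ge1$,
\begin{align}
f^k\circ u_w&=g_w\circ f^k\quad\text{on }B,\label{eq:forward}\\
f^{-k}\circ g_w&=g_w\circ f^{-k}\quad\text{on }B.\label{eq:backward}
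\end{align}
By \eqref{eq:forward}, all the maps $u_w$ lie in $\cT(f,B,m,N')$ for some $N'$ independent of $\Lambda$.

\smallskip
\noindent\emph{Step 2: two perturbations with almost the same future.}
Let $\rho\to0$ along the sequence given by Proposition~\ref{prop:future}, and define $\Lambda$ by $\rho=\Lambda^{-(3n+1)}$. Restrict $w$ to the grid whose coordinates are multiples of $\Lambda^{-p/8}$. This grid has at least $C^{-1}\Lambda^{cp^{n+1}/8}$ points. The number of classes in Proposition~\ref{prop:future} is at most $C\Lambda^{(3n+1)\eta(4p)^{n+1}}$. By \eqref{eq:eta}, for large $\Lambda$ there are two grid points $w\ne\tilde w$ such that $u_w$ and $u_{\tilde w}$ lie in the same class.

By \eqref{eq:class}, the derivatives of $u_w$ and $u_{\tilde w}$ at $x_0$ of order at most $2p$ differ by $O(\rho^{2p+1})$. A change of orthonormal frame affects only the constant. Since $u_{\tilde w}^{-1}$ is bounded in $C^{m+1}$, we obtain
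\begin{equation}\label{eq:close}
u_{\tilde w}^{-1}\circ u_w=\id+O(\rho^{2p+1})\qquad\text{as $2p$-jets at }x_0 .
\end{equation}

\smallskip
\noindent\emph{Step 3: the past tells them apart.}
Let $j\in[p,2p]$ be the least degree such that $w_\alpha\ne\tilde w_\alpha$ for some $\alpha\in I_j$. Consider
$$
\varphi=g_{\tilde w}^{-1}\circ g_w=h_{\tilde w}^{-1}\circ\big(u_{\tilde w}^{-1}\circ u_w\big)\circ h_w .
$$
It belongs to $\cG(m+1,N'')$ for some $N''$ independent of $\Lambda$. The maps $h_w$ and $h_{\tilde w}$ fix $x_0$, are tangent to the identity there, and have the same $(j-1)$-jet. So, by \eqref{eq:close}, the Taylor polynomial of degree $j$ of $\varphi$ at $x_0$ is
$$
z+\sum_{\alpha\in I_j}(w_\alpha-\tilde w_\alpha)z^\alpha e_1+O(\rho^{2p+1}).
$$
For large $\Lambda$, the error in each coefficient is less than $\rho^j=\Lambda^{-(3n+1)j}$.

In particular, $\varphi(x)\in B$ for all $x$ near $x_0$. For such $x$ and any $k\ge1$, applying \eqref{eq:backward} first to $\tilde w$ and then to $w$ gives
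$$
g_{\tilde w}\big(f^{-k}(\varphi(x))\big)=f^{-k}(g_w(x))=g_w(f^{-k}(x)).
$$
Hence $f^{-k}\circ\varphi=\varphi\circ f^{-k}$ near $x_0$. Proposition~\ref{prop:past} now shows that $|w_\alpha-\tilde w_\alpha|\le C\Lambda^{-p/4}$ for all $\alpha\in I_j$. But one of these differences is at least $\Lambda^{-p/8}$. This is a contradiction for large $\Lambda$.
\end{proof}

\subsection{Bound on the exponent}

Exponential dissipation also limits which iterates of $f$ a given symmetry can agree with.

\begin{lemma}\label{lem:bound}
Let $f\in\Diff^\infty(M)$, $g\in\cZ^\infty(f)$ and $\lambda>0$. Put $\beta=\max_M\big|\log|\det Dg|\big|$. If $g=f^k$ on a nonempty open subset of $D_\lambda(f)$, then $|k|\le\beta/\lambda$.
\end{lemma}

\begin{proof}
Assume $k\ne0$. After shrinking the open set, and replacing $f$ by $f^{-1}$ if necessary, we have $g=f^k$ on an open set $O$ with $\lambda_f(O)>\lambda$. By commutation, $g=f^k$ on every iterate of $O$. Hence $g^j=f^{kj}$ on $O$ for all $j\in\Z$, and
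$$
\vol f^{|k|j}(O)\ge e^{-\beta j}\vol O\qquad\text{for all }j\ge0 .
$$
A bounded number of further iterates changes volume by a bounded factor. Therefore $\lambda<\lambda_f(O)\le\beta/|k|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}\label{sub:proof}

Fix a countable basis of nonempty open subsets of $M$. The boundary of a closed set is nowhere dense. So the complement $\cR_0$ of the union of the boundaries of the sets $\cF(B,s,N)$, with $B$ in the basis and $s,N$ positive integers, is residual. Let $\cR$ be the set of $f$ such that $f\in\cR_0$, $f^{-1}\in\cR_0$, and all periodic points of $f$ are hyperbolic. It is residual by the Kupka--Smale theorem \cite{PM}.

Let $f\in\cR$ and $g\in\cZ^\infty(f)$. Let $U$ be a connected wandering open set with $\lambda_f(U)>\lambda>0$. We claim that
\begin{equation}\label{eq:nofree}
\text{no pair $(f,g')$ with $g'\in\cZ^\infty(f)$ is free on a basis element $B\subset U$.}
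\end{equation}
Indeed, take $\Gamma\ge\max(1,\sup\|Df^{-1}\|)$ and $s=s(\lambda,\Gamma)$. Such a pair would give $f\in\cF(B,s,N)$ for some $N$. Since $f\in\cR_0$, it would be an interior point of that set. This contradicts Proposition~\ref{prop:perturb}, because $\lambda_f(B)\ge\lambda_f(U)$.

Let $O\subset U$ be nonempty and open. By \eqref{eq:nofree}, some iterate of $g(O)$ meets $U$. So there are $k\in\Z$ and a nonempty open set $O'\subset O$ such that $g'=f^{-k}\circ g$ maps $O'$ into $U$. Suppose that $g'$ moves some point of $O'$. Then there is a basis element $B\subset O'$ with $g'(B)\subset U\setminus B$. As $U$ is wandering, $(f,g')$ is free on $B$, contrary to \eqref{eq:nofree}. Thus $g=f^k$ on $O'$.

We have shown that $g$ is locally an iterate of $f$ on an open dense subset of $U$. By Lemma~\ref{lem:bound}, only finitely many exponents occur. So $U$ is covered by finitely many of the relatively closed sets $\{x\in U:g(x)=f^k(x)\}$. These sets are pairwise disjoint, because $U$ contains no periodic point. By connectedness, $g=f^k$ on $U$ for a unique $k$.

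The same argument applies to $f^{-1}$. Hence the exponent $k$ is a well-defined locally constant function on $D(f)$, and the theorem follows.\hfill$\square$

\subsection{Proof of Corollary~\ref{cor:roots}}

Fix a connected component $W$ of $D(f)$. Each $g\in\cZ^\infty(f)$ equals $f^{k(g)}$ on $W$ for a unique integer $k(g)$, and hence also on all iterates of $W$. So $g\mapsto k(g)$ is a homomorphism to $\Z$ with $k(f)=1$. Since $f$ is central in $\cZ^\infty(f)$, we get $\cZ^\infty(f)=\langle f\rangle\times H$, where the kernel $H$ acts trivially on $W$.

An element of $H$ of finite order is an isometry of some Riemannian metric and fixes an open set pointwise. As $M$ is connected, it is the identity. Finally, if $g^q=f$ with $q\ge1$, then $g\in\cZ^\infty(f)$ and $q\,k(g)=1$, so $q=1$.\hfill$\square$

\section{Centralizer of dissipative diffeomorphisms}\label{sec:global}

We now pass from the wandering set to its closure and deduce the global statements.

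\subsection{Proof of Theorem~\ref{thm:global}}

For $k\in\Z$, consider the closed set
$$
E_k=\{x\in M:\ g(x)=f^k(x)\ \text{ and }\ Dg(x)=Df^k(x)\}.
$$
If $x\in E_k\cap E_l$ with $k\ne l$, then $f^{k-l}$ fixes $x$ and its derivative there is the identity. This is impossible, since all periodic points of $f$ are hyperbolic. So the sets $E_k$ are pairwise disjoint.

By Theorem~\ref{thm:local} and Lemma~\ref{lem:bound}, finitely many of them cover $D_\lambda(f)$, and therefore also its closure. Every connected subset of this closure is then contained in a single $E_k$.\hfill$\square$

\subsection{Proof of Corollary~\ref{cor:attractor}}

Take $0<\lambda<\lambda_f(V)$. The attractor $A_V$ lies in $f^k(V)$ for all $k\ge0$, so it has zero volume. Thus $W_V\setminus A_V$ is dense in $W_V$. Each of its points has a wandering neighborhood $U$ with $f^j(U)\subset V$ for some $j$, and then $\lambda_f(U)\ge\lambda_f(V)>\lambda$. Hence $\overline{W_V}\subset\overline{D_\lambda(f)}$, and Theorem~\ref{thm:global} applies.\hfill$\square$

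\subsection{Proof of Corollary~\ref{cor:open}}

Let $f$ be dissipative. The sets $R^\pm$ of Definition~\ref{def:diss} are disjoint and invariant. So there are $\lambda>0$ and disjoint compact neighborhoods $V^\pm$ of $R^\pm$ such that
\begin{equation}\label{eq:V}
\begin{gathered}
f(V^-)\cap V^+=f(V^+)\cap V^-=\emptyset,\\
|\det Df^N|<e^{-2\lambda N}\ \text{ on }V^-,\qquad|\det Df^N|>e^{2\lambda N}\ \text{ on }V^+ .
\end{gathered}
\end{equation}
If $f'$ is $C^1$-close to $f$, then $f'$ also satisfies \eqref{eq:V}, and $R(f')\subset V^-\cup V^+$. The sets $R(f')\cap V^\pm$ are then compact and invariant, so $f'$ is dissipative. This proves openness.

By Theorem~\ref{thm:global}, it remains to show that $D_\lambda(f)$ is dense. Every forward orbit converges to $R(f)$, so by \eqref{eq:V} it eventually stays in $V^-$ or eventually stays in $V^+$. Thus $M$ is the union of the closed sets
$$
X_j^\pm=\{x:\ f^k(x)\in V^\pm\ \text{for all }k\ge j\},\qquad j\ge0 .
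$$
Each $X_j^+$ has zero volume, for otherwise the volume of its iterates would be unbounded. By Baire's theorem, the interiors of the sets $X_j^-$ have dense union.

The sets $R^\pm$ also have zero volume, being invariant under a map that strictly contracts or strictly expands volume on them. So $R(f)$ is nowhere dense. It follows that a dense set of points have a wandering neighborhood $U$ contained in some $X_j^-$. For such $U$, \eqref{eq:V} gives $\lambda_f(U)\ge2\lambda$. Hence $D_\lambda(f)$ is dense.\hfill$\square$

\section{Examples and applications}\label{sec:examples}

The examples below illustrate the scope of the results, and the final questions mark their limits.

\begin{example}[Volume contracting maps of a ball]\label{ex:ball}
Let $f$ be an orientation preserving smooth embedding of a closed $n$-ball $D$ into its interior, with $|\det Df|<1$. Regard $D$ as a round ball about the sink of a north-south map of $\mathbb S^n$. By the disc theorem \cite[Chapter~8]{Hi}, $f$ is the restriction to $D$ of the north-south map followed by a diffeomorphism supported in the interior of $D$.

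The chain recurrent set of this extension consists of the source and a compact subset of $D$, so the extension is dissipative. By Corollary~\ref{cor:open}, it has a $C^1$-neighborhood in which a $C^\infty$-generic diffeomorphism has trivial centralizer, whatever the dynamics inside $D$ may be.
\end{example}

\begin{example}[Newhouse domains]
In Example~\ref{ex:ball}, take $n=2$ and an area contracting map with a homoclinic tangency, such as one obtained by unfolding a strongly dissipative horseshoe. By \cite{Ne74,Ne79}, arbitrarily near it there are open sets in which a generic diffeomorphism has infinitely many sinks, and hence is not Axiom A. A $C^\infty$-generic diffeomorphism in these open sets has trivial centralizer.
\end{example}

\begin{example}[Discrete Lorenz attractors]
The Lorenz vector field \cite{Lo} has constant negative divergence and points into a large ellipsoid. Its time-one map commutes with the whole flow. On the other hand, that map is as in Example~\ref{ex:ball}, so a $C^\infty$-generic small perturbation of its extension to $\mathbb S^3$ has trivial centralizer. This holds for all positive values of the parameters. Unlike the result for flows in \cite{BRV}, it uses neither a geometric model nor expansiveness.
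\end{example}

\begin{example}[Axiom A diffeomorphisms]
Let $f\in\cR$ be Axiom A but not Anosov. The basins of its finitely many attracting basic sets have dense union, and none of these basic sets is an attractor for $f^{-1}$. By the pressure criterion in \cite[Chapter~4]{Bo}, the volume of the set of points whose first $k$ backward iterates stay near one of them decays exponentially in $k$. So the union $V$ of small trapping neighborhoods of these sets has $\lambda_f(V)>0$. By Corollary~\ref{cor:attractor}, the centralizer of $f$ is trivial. This recovers, in class $C^\infty$, the genericity statements of \cite{PY1,Fi} for non-Anosov maps.
\end{example}

The volumes of the iterates of any wandering open set are summable, and Proposition~\ref{prop:past} needs nothing more. Exponential decay is used only in Proposition~\ref{prop:future} and Lemma~\ref{lem:bound}.

\medskip
\noindent\textbf{Question 1:} For a $C^\infty$-generic diffeomorphism $f$, is every element of $\cZ^\infty(f)$ locally an iterate of $f$ on a dense subset of the wandering set?
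\medskip

For a flow, the curve given by Lemma~\ref{lem:bes} could run along the orbits, where it carries no information.

\medskip
\noindent\textbf{Question 2:} Does a $C^\infty$-generic dissipative flow, possibly with singularities, commute with no diffeomorphisms other than its own time-$t$ maps?

\end{document}
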